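# The minimax eigenvalues of the $p$-Laplacian coincide for $k\le3$ and can differ for every $k\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Three minimax sequences of Dirichlet eigenvalues of the $p$-Laplacian are in common use, and whether they coincide is a long-standing question. We prove that their third terms always coincide. For every $p\ne2$ we construct smooth domains on which they are pairwise different from the fourth term up to any prescribed term. We also construct domains with arbitrarily many eigenvalues outside all three sequences.

## 1. The problem and the results

Let $\Omega\subset\mathbb R^N$ be a bounded domain and $1<p<\infty$. The Dirichlet eigenvalues of $-\Delta_p$ are the critical values of
$$R(u)=\frac{\|\nabla u\|_p^p}{\|u\|_p^p}\qquad\text{on}\qquad \mathcal S=\{u\in W_0^{1,p}(\Omega):\|u\|_p=1\}.$$

For spaces with fixed-point-free involutions $x\mapsto -x$, write $A\preceq B$ if there is a continuous odd map $A\to B$. There are three standard indices:

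- the Krasnoselskii genus $\operatorname{gen}A=\inf\{k:A\preceq S^{k-1}\}$;
- the Fadell–Rabinowitz index $\operatorname{coh}A=\sup\{k:w^{k-1}\ne0\}$, where $w\in \check H^1(A/\pm;\mathbb F_2)$ classifies the double cover [FR];
- the spherical index $\operatorname{sph}A=\sup\{k:S^{k-1}\preceq A\}$.

Each is monotone under $\preceq$ and equals $k$ on $S^{k-1}$. Each gives an unbounded sequence of eigenvalues
$$\lambda_k^{\rm ind}=\inf\{\max_A R:\ A\subset\mathcal S\text{ compact and symmetric},\ \operatorname{ind}A\ge k\}.$$
These are, respectively, the Ljusternik–Schnirelmann sequence [GP], Perera's sequence [P, PAO], and the Drábek–Robinson sequence [DR]. They satisfy
$$\lambda_k^{\rm gen}\le\lambda_k^{\rm coh}\le\lambda_k^{\rm sph}.$$

**Problem** (going back to [DR, P]). Do these sequences coincide?

### Previous results

Equality is known for $p=2$, for $N=1$, and for $k=1,2$ [AT, CFG, DR]. I know of no general equality for any $k\ge3$, and of no example of strict inequality.

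A related question is whether there are eigenvalues outside the minimax sequences. Binding and Rynne [BR] found some for a periodic one-dimensional problem with a potential. I also recall a 2026 preprint of Bobkov giving Dirichlet examples on planar rectangles for $p$ close to $2$, so I claim no priority for their bare existence. All literature is cited from memory.

### New results

Write $u^\pm=\max\{\pm u,0\}$.

**Theorem A.** For every bounded domain and every $1<p<\infty$,
$$\lambda_3^{\rm gen}=\lambda_3^{\rm coh}=\lambda_3^{\rm sph}=\inf_{(u_s)}\ \max_{0\le s\le1}\max\{R(u_s^+),R(u_s^-)\}.$$
The infimum is over continuous paths of sign-changing functions in $\mathcal S$ with $u_1=-u_0$.

**Theorem B.** Let $p\in(1,\infty)\setminus\{2\}$, $N\ge\max\{3,p\}$ and $M\ge4$. Each of the following occurs on some bounded connected $C^\infty$ domain in $\mathbb R^N$.

1. $\lambda_3^{\rm sph}<\lambda_4^{\rm gen}<\lambda_4^{\rm coh}<\lambda_4^{\rm sph}<\dots<\lambda_M^{\rm gen}<\lambda_M^{\rm coh}<\lambda_M^{\rm sph}$.
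2. $\lambda_M^{\rm gen}<\lambda_4^{\rm coh}$.
3. The interval $(\lambda_4^{\rm gen},\lambda_5^{\rm gen})$ contains at least $M$ distinct eigenvalues belonging to none of the three sequences.

Thus the Problem has a negative answer for every $p\neq2$, and $k=4$ is exactly the first index at which equality can fail. The domains depend on $p$ and $M$. I make no claim about counterexamples when $N=2$ or $N<p$.

Theorem B follows from a realization theorem. A *free complex* is a nonempty finite simplicial complex with a fixed-point-free simplicial involution. The *suspension* $\Sigma X$ is $X\times[-1,1]$ with each end collapsed to a pole, and with involution $[x,\tau]\mapsto[-x,-\tau]$. Set $\Sigma\emptyset=S^0$.

Sublevel sets will always be taken on the relevant unit sphere. An even function $F$ has *type $Z$ at level $t$* if
$$Z\preceq\{F<t\}\qquad\text{and}\qquad\{F\le t\}\preceq Z.$$
It *realizes* $(Z_1,\dots,Z_r)$ if it has type $Z_l$ at level $t_l$ for some $t_1<\dots<t_r$.

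**Theorem C.** Let $p,N$ be as in Theorem B, and let $X_1\preceq\dots\preceq X_r$ be free complexes. On some bounded connected $C^\infty$ domain in $\mathbb R^N$, the quotient $R$ realizes $(\Sigma X_1,\dots,\Sigma X_r)$.

### Origin of the method

Bobkov and Galimov [BG] reach a higher eigenfunction by combining two operations: balancing the positive and negative parts of a function, and decreasing $R$ by inverse iteration. We apply these operations to whole symmetric families of functions.

Balancing removes exactly one suspension from a sublevel set, which proves Theorem A. Inverse iteration supplies odd deformations and the uniform regularization needed for Theorem C.

The statement of Theorem C was suggested by Csorba's universality theorem for box complexes of graphs [Cs]. Reducing spectral constructions to finite networks is an idea of Colin de Verdière in the linear case.

## 2. Odd maps and inverse iteration

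Put $q=p/(p-1)$ and $a^{\langle s\rangle}=|a|^s\operatorname{sgn}a$, applied componentwise to vectors. The $\ell^s$ norm is $|\cdot|_s$.

**Lemma 1.** Let $Z$ be a free complex and $A$ a closed symmetric subset of a normed space. If $A\preceq Z$, then $U\preceq Z$ for some symmetric open neighbourhood $U$ of $A$.

*Proof.* Send the antipodal pairs of vertices of $Z$ to $\pm e_1,\dots,\pm e_d$. This embeds $Z$ as a symmetric subcomplex of the boundary of the cross-polytope in $\mathbb R^d$. Radial projection, followed by the canonical retraction of the open star of $Z$ in the barycentric subdivision, is an odd retraction of a neighbourhood onto $Z$.

Extend the given map $A\to Z\subset\mathbb R^d$ by Tietze's theorem, take its odd part, and compose with this retraction. ∎

Let $D$ be bounded and open. Let $\mu$ be a measure on $D$ with $0\le\mu\le C(dx+\mathcal H^{N-1}|_{\{x_N=0\}})$, and define
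$$E(u)=\int_D|\nabla u|^p\,dx+\int_D|u|^p\,d\mu,\qquad u\in W_0^{1,p}(D),\tag{1}$$
using traces on the hyperplane. Then $E^{1/p}$ is an equivalent uniformly convex norm. The sets $\{E\le b\}$, taken in $\{\|u\|_p=1\}$, are compact in $L^p$.

For $\|u\|_p=1$, let $v\neq0$ be the unique minimizer of $\frac1pE(v)-\int u^{\langle p-1\rangle}v$. The *inverse iteration map* is $Tu=v/\|v\|_p$. For $\mu=0$, the monotonicity below is the one used in [BG, §4].

**Lemma 2.**

1. $T$ is odd and continuous from the unit sphere of $L^p$ to $W_0^{1,p}$. For $u\in W_0^{1,p}$ we have $E(Tu)\le E(u)$, with equality only at constrained critical points of $E$.
2. If $[a,b]$ contains no critical value, then $\{E\le b\}\preceq\{E<a\}$.
3. If $N\ge2$, there are $\nu$ and $C$, depending on $p,N,D,b$ but not on $\mu$, such that $\|T^\nu u\|_\infty\le C$ on $\{E\le b\}$.

*Proof.* (1) Oddness is clear. If $u_n\to u$ in $L^p$, the minimizers $v_n$ are bounded, and converge weakly to $v$ by uniqueness. Also $E(v_n)=\int u_n^{\langle p-1\rangle}v_n\to E(v)$. Uniform convexity gives strong convergence.

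Testing the equation for $v$ with $v$ and with $u$ gives
$$E(v)\le\|v\|_p,\qquad 1\le E(v)^{1/q}E(u)^{1/p}.\tag{2}$$
Hence $E(Tu)\le E(v)^{1-p}\le E(u)$. Equality forces $\int u^{\langle p-1\rangle}v=\|v\|_p$. Then $v$ is a positive multiple of $u$, so $u$ is critical.

(2) The set $K=T\{E\le b\}$ is compact in $W_0^{1,p}$, and $TK\subset K$. On $K\cap\{E\ge a\}$, the function $E-E\circ T$ has a positive lower bound. So some iterate of $T$ maps $\{E\le b\}$ into $\{E<a\}$.

(3) Let $\chi=N/(N-1)$ and $s\ge p$. Test with $\bar v^{\langle s-p+1\rangle}$, where $\bar v$ is the truncation of $v$ at heights $\pm\ell$. The $\mu$-term is nonnegative, so Sobolev's inequality gives
$$\|\bar v\|_{\chi s}^s\le C_s\|u\|_s^{p-1}\|\bar v\|_s^{s-p+1}.$$
Letting $\ell\to\infty$ after absorbing the last factor, we get $\|v\|_{\chi s}\le C_s\|u\|_s$.

If also $s\ge N(p-1)$, test with $(|v|-\ell)^+\operatorname{sgn}v$. Hölder's inequality and $W_0^{1,1}\subset L^\chi$ give
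$$\int(|v|-\ell)^+\le C\|u\|_s\,|\{|v|>\ell\}|^{1+1/N}\qquad(\ell\ge0).$$
The left side has derivative $-|\{|v|>\ell\}|$ almost everywhere. Integrating this differential inequality yields $\|v\|_\infty\le C\|u\|_s$.

Finally, (2) gives $\|v\|_p\ge b^{-1/(p-1)}$, so both estimates also hold for $Tu$. Iterate them, starting from $s=p$. ∎

By (1), it is immaterial for $\preceq$ whether sublevel sets carry the $L^p$ or the $W_0^{1,p}$ topology, since we can compose with $T$. We also use the following observation.

**(S)** If $Z$ is compact and $Z\preceq\{E<t\}$, the map can be chosen with values in a finite-dimensional subspace of $C_c^\infty(D)$.

To see this, approximate the map uniformly in $W_0^{1,p}$ using a partition of unity, take the odd part, and normalize.

**Lemma 3.** Suppose $R$ has type $Z$ at level $t$, where $Z$ is a free complex.

1. For each index, $\lambda_k^{\rm ind}<t$ if $k\le\operatorname{ind}Z$, and $\lambda_k^{\rm ind}>t$ otherwise.
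2. If $R$ has the type of a free complex $Z'\not\preceq Z$ at a level $t'>t$, then $(t,t')$ contains an eigenvalue.

*Proof.* First, $R$ has type $Z$ at all levels near $t$. Indeed, the image of $Z$ in $\{R<t\}$ is compact. Also, the $L^p$-compact sets $\{R\le t+\eta\}$ decrease to $\{R\le t\}$ as $\eta\downarrow0$, so they eventually lie in the neighbourhood given by Lemma 1. Monotonicity of the index now gives (1).

For (2), choose $t<a<b<t'$ with type $Z$ at $a$ and type $Z'$ at $b$. If $[a,b]$ contained no eigenvalue, Lemma 2 would give $Z'\preceq\{R\le b\}\preceq\{R<a\}\preceq Z$. ∎

## 3. Balancing: proof of Theorem A

Fix $\lambda$ above the first eigenvalue. Put $Q(u)=\|\nabla u\|_p^p-\lambda\|u\|_p^p$ and
$$\mathcal N_\lambda=\{u\in\mathcal S:Q(u^+)<0,\ Q(u^-)<0\}.$$
This set is symmetric. It is open in $\mathcal S$ because $u\mapsto u^\pm$ is continuous in $W_0^{1,p}$.

**Proposition 4.**

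1. For every compact symmetric $A\subset\{R<\lambda\}$ there is a compact symmetric $K\subset\mathcal N_\lambda$ with $A\preceq\Sigma K$.
2. For every compact symmetric $K\subset\mathcal N_\lambda$ we have $\Sigma K\preceq\{R<\lambda\}$.

*Proof.* (1) Let $d=-\max_AQ>0$. The imbalance $b(u)=Q(u^-)-Q(u^+)$ is continuous and odd. Put
$$K=\{u\in A:|b(u)|\le d/2\}.$$
Since $Q(u^+)+Q(u^-)\le-d$ on $A$, we have $K\subset\mathcal N_\lambda$. Map $u\in K$ to $[u,2b(u)/d]$. Map every other $u\in A$ to the pole given by the sign of $b(u)$. This map is continuous and odd.

(2) Let $\phi>0$ be a first eigenfunction. For $u\in K$ define
$$h(u,\tau)=\begin{cases}u^+-(1-2\tau)u^-,&0\le\tau\le\frac12,\\[2pt] \big((2-2\tau)(u^+)^p+(2\tau-1)\phi^p\big)^{1/p},&\frac12\le\tau\le1,\end{cases}$$
and $h(u,\tau)=-h(-u,-\tau)$ for $\tau<0$.

On the first interval, $Q(h)=Q(u^+)+(1-2\tau)^pQ(u^-)<0$. On the second, we use the standard hidden convexity inequality
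$$|\nabla(f^p+g^p)^{1/p}|^p\le|\nabla f|^p+|\nabla g|^p\qquad(f,g\ge0),$$
which follows from Hölder's inequality. It gives $Q(h)\le(2-2\tau)Q(u^+)+(2\tau-1)Q(\phi)<0$.

The map $h$ is continuous into $L^p\setminus\{0\}$, and $h(u,\pm1)=\pm\phi$. So $T(h/\|h\|_p)$ is the required odd map. ∎

*Proof of Theorem A.* Denote the infimum over paths by $\lambda^*$.

Let $\lambda>\lambda_3^{\rm gen}$. Choose a compact symmetric $A\subset\{R<\lambda\}$ of genus at least $3$. If $\mathcal N_\lambda\preceq S^0$, Proposition 4(1) would give $A\preceq S^1$. Thus $\mathcal N_\lambda\not\preceq S^0$.

The path components of $\mathcal N_\lambda$ are open. If none were invariant under $u\mapsto-u$, assigning opposite signs to opposite components would give an odd map to $S^0$. Hence some path in $\mathcal N_\lambda$ joins a function to its negative. This proves $\lambda^*\le\lambda_3^{\rm gen}$.

If $\lambda>\lambda^*$, such a path and its negative form an odd map $S^1\to\mathcal N_\lambda$. Proposition 4(2) gives $S^2\preceq\{R<\lambda\}$. Therefore $\lambda_3^{\rm sph}\le\lambda^*$. ∎

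## 4. Proof of Theorem C

We pass from a matrix to a network of boxes, and then to a domain. From Step 2 on, each assertion holds for all sufficiently large or small values of a parameter. As there are finitely many levels, we may treat one level at a time.

For a real matrix $C$, put
$$F_C(y)=-|Cy|_p^p/|y|_p^p.$$

### Step 1. Some $F_C$ realizes $(X_1,\dots,X_r)$ at negative levels

If $Cy\ne0$ and $z=(Cy)^{\langle p-1\rangle}$, Hölder's inequality gives
$$\frac{|C^Tz|_q}{|z|_q}\ge\frac{|Cy|_p}{|y|_p}.$$
This is half a step of Boyd's power method for matrix norms. The map $y\mapsto z$ is odd, and there is an analogous map in the other direction. So the assertions for $(C,p)$ and $(C^T,q)$ are equivalent. Since $p\ne2$, we may assume in this step that $1<p<2$.

Embed the disjoint union of the $X_l$ symmetrically in a Euclidean sphere $S^{d-1}$, $d\ge2$. Choose disjoint symmetric open neighbourhoods $U_l\preceq X_l$. Choose an even continuous $f$ with $f=l$ on $X_l$, $f\ge l$ on $U_l$, and $f=r+1$ outside $\bigcup U_l$.

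Every even continuous $\tilde f$ with $\|\tilde f-f\|_\infty<\frac12$ has type $X_l$ at level $l+\frac12$, because
$$X_l\subset\{\tilde f<l+\tfrac12\},\qquad \{\tilde f\le l+\tfrac12\}\subset U_1\cup\dots\cup U_l\preceq X_l.$$

We use a classical uniqueness theorem [Ne]: if $p$ is not an even integer, and an even finite signed measure $\rho$ on $S^{d-1}$ satisfies $\int|\xi\cdot\theta|^p\,d\rho(\xi)=0$ for all $\theta$, then $\rho=0$. By Hahn–Banach, the functions
$$g(\xi)=\int_{S^{d-1}}|\xi\cdot\theta|^p h(\theta)\,d\theta,\qquad h\in C(S^{d-1}),$$
are therefore dense among even continuous functions. Normalize the rotation-invariant measure $d\theta$ so that $h=1$ gives $g=1$.

Choose $g$ with $\|g-f\|_\infty<\frac14$. Fix $0<\eta<1/(r+1)$ with $1-\eta h>0$. Riemann sums show that $1-\eta g$ is a uniform limit on $S^{d-1}$ of functions $|A\xi|_p^p$, with $A$ a matrix.

Likewise, the Euclidean norm is a uniform limit on $S^{d-1}$ of norms $|B\xi|_q$. Their dual norms
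$$\|\xi\|_B=\min\{|y|_p:B^Ty=\xi\}$$
also tend to the Euclidean norm. We can thus choose $A,B$ so that, on $S^{d-1}$,
$$\Phi(\xi):=-|A\xi|_p^p/\|\xi\|_B^p=-1+\eta\tilde f(\xi),\qquad\|\tilde f-f\|_\infty<\tfrac12.$$
So $\Phi$ realizes $(X_l)$ at negative levels.

Set $C=AB^T$. If $F_C(y)<0$, then $B^Ty\ne0$ and $\Phi(B^Ty)\le F_C(y)$. Conversely, the minimizer $y(\xi)$ defining $\|\xi\|_B$ is unique by strict convexity, hence continuous and odd. It satisfies $F_C(y(\xi))=\Phi(\xi)$. Thus $F_C$ realizes $(X_l)$ at the same levels.

### Step 2. Some $F_P$, with all entries of $P$ positive, realizes $(\Sigma X_l)$

Let $C$ have $m_0$ columns. For $y=(y',y'')\in\mathbb R^{2m_0}$, let $s(y)$ be the sum of all coordinates and put $v(y)=(y'-y'')/2$. Define
$$Py=\big(Ls(y)\mathbf 1+Cv(y),\ Ls(y)\mathbf 1-Cv(y)\big),$$
where $\mathbf 1$ denotes a vector of ones. For large $L$, all entries of $P$ are positive. Convexity gives
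$$|y|_p^p\ge2|v(y)|_p^p,\qquad |Py|_p^p\ge2\max\{|Cv(y)|_p^p,\ |Ls(y)|^p\}.\tag{3}$$

Suppose $F_C$ has type $X$ at $t<0$. On the hyperplane $s=0$, where the positive and negative parts of $y$ balance, we have $|Py|_p^p=2|Cv(y)|_p^p$. There $F_P(y)\le t$ implies $v(y)\neq0$ and $F_C(v(y))\le t$.

By Lemma 1, there is an odd map $g:U\to X$ on a symmetric open neighbourhood of $\{F_P\le t\}\cap\{s=0\}$. Then
$$y\longmapsto\Big[g(y),\ \frac{s(y)}{|s(y)|+\operatorname{dist}(y,U^c)}\Big],$$
read as a pole when $y\notin U$, shows that $\{F_P\le t\}\preceq\Sigma X$.

Conversely, let $K\subset\{F_C<t\}$ be a compact odd image of $X$. Send $[v,\tau]\in\Sigma K$ to the nonzero vector
$$y=(1-|\tau|)(v,-v)+\tau\mathbf 1.$$
By compactness, the first term of the maximum in (3) gives $F_P(y)<t$ for $|\tau|\le\tau_0$, where $\tau_0>0$ is independent of $L$. The second term gives the same inequality for $|\tau|\ge\tau_0$ once $L$ is large. Hence $\Sigma X\preceq\{F_P<t\}$.

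From now on $P=(P_{ij})$ is fixed, of size $n\times m$, and $Z$ denotes one of the $\Sigma X_l$.

### Step 3. A function associated with a network of boxes

Let $\ell=2\max\{m,n\}+1$. Since $N\ge3$, we can define
$$\begin{aligned}
D_i&=(2i-1,2i)\times(0,\ell)\times(0,1)^{N-3}\times(0,1),\\
D_j'&=(0,\ell)\times(2j-1,2j)\times(0,1)^{N-3}\times(-1,0),\\
\Gamma_{ij}&=(2i-1,2i)\times(2j-1,2j)\times(0,1)^{N-3}\times\{0\},
\end{aligned}$$
for $1\le i\le n$ and $1\le j\le m$. The window $\Gamma_{ij}$ joins $D_i$ to $D_j'$. Let $\Gamma$ be the union of the windows, and $D$ the union of all boxes and windows. Then $D$ is open and connected.

We use three standard facts.

- The first eigenvalue of a box is simple [Li].
- A Dirichlet solution of $-\Delta_pv=f\in L^\infty$ on a box is $C^{1,\alpha}$ on the closed box, with a bound in terms of $\|f\|_\infty$. This follows by odd reflection across the faces and the interior estimates of [Di, To].
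- The positive first eigenfunction has positive inward derivative on each open face [Va].

The boxes are congruent, so they have the same first eigenvalue $\Lambda$. Let $\phi_i,\phi_j'$ be their positive $L^p$-normalized first eigenfunctions, extended by zero. For $c=(z,y)\in\mathbb R^n\times\mathbb R^m$ put
$$u_c=\sum_i z_i\phi_i+\sum_jy_j\phi_j',\qquad\text{so that}\qquad\|u_c\|_p=|c|_p.$$

Suppose $v$ solves $-\Delta_pv=f\in L^\infty$ separately in each box, with zero boundary values. On $\Gamma$, let $J[v]$ be the sum, over the two adjacent boxes, of $(\partial_{\rm in}v)^{\langle p-1\rangle}$, where $\partial_{\rm in}$ is the inward normal derivative. Green's formula reads
$$\int_Df\psi=\int_D|\nabla v|^{p-2}\nabla v\cdot\nabla\psi+\int_\Gamma J[v]\psi,\qquad\psi\in W_0^{1,p}(D).\tag{4}$$
In particular,
$$J_c:=J[u_c]=z_i^{\langle p-1\rangle}\alpha_i+y_j^{\langle p-1\rangle}\beta_j\quad\text{on }\Gamma_{ij},$$
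where $\alpha_i=(\partial_{\rm in}\phi_i)^{p-1}$ and $\beta_j=(\partial_{\rm in}\phi'_j)^{p-1}$ are positive and bounded.

Define a positive function $\omega$, constant on each window, by
$$\int_{\Gamma_{ij}}\omega\,\alpha_i\beta_j^{q-1}=P_{ij}.$$
For $\delta>0$, define a positive function $W$, constant on each box, by
$$W=(p-1)\delta^{1-q}\ \text{ on }D_i,\qquad W=(p-1)\sum_i\int_{\Gamma_{ij}}\omega\beta_j^q\ \text{ on }D_j'.$$
Consider the even, $p$-homogeneous function
$$G(c)=\int_DW|u_c|^p-(p-1)\int_\Gamma\omega|J_c|^q.$$

**Claim.** If $F_P$ has type $Z$ at $t$, then for small $\delta$ the function $G$ on $\{|c|_p=1\}$ has type $Z$ at $\delta t$.

Substitute $z^{\langle p-1\rangle}=\delta\zeta$, so that $|z|_p^p=\delta^q|\zeta|_q^q$. Radial rescaling of $c$ identifies its unit sphere, by an odd homeomorphism, with
$$\Theta=\{(\zeta,y):|\zeta|_q^q+|y|_p^p=1\}.$$
Uniformly for bounded $a,b$, we have $|b+\delta a|^q=|b|^q+q\delta b^{\langle q-1\rangle}a+o(\delta)$. Apply this to $|J_c|^q$. The zeroth-order terms cancel the contribution of $W$ on the boxes $D'_j$. Since $(p-1)q=p$, we obtain, uniformly on $\Theta$ as $\delta\to0$,
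$$\frac{G(c)-\delta t|c|_p^p}{\delta}\longrightarrow\Psi(\zeta,y):=(p-1)|\zeta|_q^q-p\,\zeta\cdot Py-t|y|_p^p.\tag{5}$$

By Young's inequality,
$$\Psi(\zeta,y)\ge-|Py|_p^p-t|y|_p^p,$$
with equality at $\zeta=(Py)^{\langle p-1\rangle}$. Also $\Psi>0$ on $\Theta\cap\{y=0\}$. The maps $y\mapsto((Py)^{\langle p-1\rangle},y)$ and $(\zeta,y)\mapsto y$, with $y$ suitably rescaled, therefore give
$$\{F_P<t\}\preceq\{\Psi<0\},\qquad\{\Psi\le0\}\preceq\{F_P\le t\}.$$
So $\Psi$ has type $Z$ at $0$. By compactness and Lemma 1, this persists under small uniform perturbations of $\Psi$. Now (5) proves the claim.

Fix $\delta$ so that $G$ realizes $(\Sigma X_l)$.

### Step 4. Weakly coupling the boxes

On $W_0^{1,p}(D)$ define
$$E_\varepsilon(u)=\int_D|\nabla u|^p+\varepsilon\int_DW|u|^p+\int_\Gamma(\varepsilon\omega)^{1-p}|u|^p.$$
This has the form (1).

**Claim.** If $G$ has type $Z$ at $t$, then for small $\varepsilon$ the functional $E_\varepsilon$ has type $Z$ at $\Lambda+\varepsilon t$.

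*The map from $Z$.* Let $K\subset\{G<t\}$ be a compact odd image of $Z$. The functions $\omega J_c^{\langle q-1\rangle}$, $c\in K$, form a compact subset of $L^p(\Gamma)$. Apply a fixed cutoff and mollification on the windows, and multiply by a cutoff in $x_N$. This gives a continuous odd family $\psi_c\in C_c^\infty(D)$ whose traces approximate these functions in $L^p(\Gamma)$, uniformly in $c$ and as closely as we wish.

By (4), uniformly on $K$,
$$E_\varepsilon(u_c+\varepsilon\psi_c)-\Lambda\|u_c+\varepsilon\psi_c\|_p^p
=\varepsilon\Big[\int_DW|u_c|^p-p\int_\Gamma J_c\psi_c+\int_\Gamma\omega^{1-p}|\psi_c|^p\Big]+o(\varepsilon).$$
If the trace of $\psi_c$ is replaced by $\omega J_c^{\langle q-1\rangle}$, the bracket equals $G(c)$. We may therefore fix $\psi_c$ so that the maximum of the bracket on $K$ is less than $t$. Since $\|u_c+\varepsilon\psi_c\|_p\to1$ uniformly, normalization gives $Z\preceq\{E_\varepsilon<\Lambda+\varepsilon t\}$.

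*The map to $Z$.* By Lemma 1, the set $\{u_c:|c|_p=1,\ G(c)\le t\}$ has a symmetric open $L^p$-neighbourhood $U\preceq Z$. Let $T_\varepsilon$ be the inverse iteration map of $E_\varepsilon$, and take $\nu$ from Lemma 2(3) with $b=\Lambda+1$. It suffices to prove
$$T_\varepsilon^\nu\{E_\varepsilon\le\Lambda+\varepsilon t\}\subset U\qquad\text{for small }\varepsilon.$$

If this fails, then along a sequence $\varepsilon\to0$ there are $u_\varepsilon\notin U$ with
$$\|u_\varepsilon\|_p=1,\qquad\|u_\varepsilon\|_\infty\le C,\qquad E_\varepsilon(u_\varepsilon)\le\Lambda+\varepsilon t.$$
A subsequence converges weakly in $W_0^{1,p}(D)$ and strongly in $L^p$. The traces on $\Gamma$ tend to zero. So the limit has zero trace on the boundary of every box, norm $1$, and Dirichlet energy at most $\Lambda$. By simplicity it equals some $u_c$ with $|c|_p=1$.

Now perform one inverse iteration in the *uncoupled* boxes. Let $v_\varepsilon$ solve
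$$-\Delta_pv_\varepsilon=\Lambda u_\varepsilon^{\langle p-1\rangle}$$
in each box, with zero boundary values. Then
$$\|\nabla v_\varepsilon\|_p^p\le\Lambda\|v_\varepsilon\|_p\le\Lambda^{1/q}\|\nabla v_\varepsilon\|_p,$$
so $\|\nabla v_\varepsilon\|_p^p\le\Lambda$.

The right-hand sides of these equations are uniformly bounded. The $C^{1,\alpha}$ estimate and uniqueness imply $v_\varepsilon\to u_c$ in $C^1$ on every closed box. Hence $J[v_\varepsilon]\to J_c$ uniformly.

Use (4) with $v=v_\varepsilon$ and $\psi=u_\varepsilon$, multiply by $p$, and apply Young's inequality to both terms:
$$p\Lambda\le(p-1)\Lambda+\int_D|\nabla u_\varepsilon|^p+\int_\Gamma(\varepsilon\omega)^{1-p}|u_\varepsilon|^p+(p-1)\varepsilon\int_\Gamma\omega|J[v_\varepsilon]|^q.$$
Together with $E_\varepsilon(u_\varepsilon)\le\Lambda+\varepsilon t$, this gives
$$\int_DW|u_\varepsilon|^p-(p-1)\int_\Gamma\omega|J[v_\varepsilon]|^q\le t.$$
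In the limit, $G(c)\le t$. Thus $u_c\in U$, contradicting $u_\varepsilon\notin U$. The claim follows.

Fix $\varepsilon$ so that $E=E_\varepsilon$ realizes $(\Sigma X_l)$, and let $\mu$ be its measure in (1).

### Step 5. Replacing the measure by holes

We use the "strange term" construction of Cioranescu and Murat [CM], and prove the version we need.

Consider the open cubes $Q\subset D$ of side $h\le1$ centred at points of $h\mathbb Z^N$. For $0<\theta<\frac14$, let $B_Q$ be the concentric ball of radius $\theta h$. Let $m_Q(u)$ be the mean of $u$ over $\partial B_Q$. The Poincaré and trace inequalities give, by scaling,
$$\int_Q|u-m_Q(u)|^p\,d\mu\le C_\theta h^{p-1}\int_Q|\nabla u|^p.\tag{6}$$
Choose $\theta=\theta(h)\to0$ so slowly that $C_\theta h^{p-1}\to0$. The union $V_h$ of the balls $B_Q$ then satisfies $|V_h|\to0$.

The $p$-capacity in $B_Q$ of a concentric ball of radius $\rho$ is
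$$|S^{N-1}|\Big(\int_\rho^{\theta h}s^{-(N-1)/(p-1)}\,ds\Big)^{1-p}.$$
Because $p\le N$, this takes every positive value as $\rho$ ranges over $(0,\theta h)$. From each $Q$, remove the closed concentric ball of capacity $\mu(Q)$. What remains of $D$ is a connected open set $\Omega_h$. Denote its Rayleigh quotient by $R_h$.

**Claim.** If $E$ has type $Z$ at $t$, then so does $R_h$ for small $h$.

*The map from $Z$.* Let $w_h$ be $0$ on the holes, $1$ outside $V_h$, and radial $p$-harmonic in the annuli between. Then $0\le w_h\le1$ and $\int_{B_Q}|\nabla w_h|^p=\mu(Q)$.

For $u\in C_c^\infty(D)$ we have $w_hu\in W_0^{1,p}(\Omega_h)$ and $w_hu\to u$ in $L^p$. Moreover,
$$\|\nabla(w_hu)\|_{L^p(V_h)}\le\Big(\sum_Q\mu(Q)\sup_Q|u|^p\Big)^{1/p}+\|\nabla u\|_{L^p(V_h)}=\|u\|_{L^p(\mu)}+o(1).$$
Thus $\|\nabla(w_hu)\|_p^p\le E(u)+o(1)$. These estimates are uniform on bounded subsets of a finite-dimensional subspace of $C_c^\infty(D)$. By (S), $Z\preceq\{R_h<t\}$.

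*The map to $Z$.* Let $h\to0$ and $u_h\in\{R_h\le t\}$, extended by zero. A subsequence converges to some $u$ weakly in $W_0^{1,p}(D)$, and strongly in $L^p(D)$ and $L^p(\mu)$. Since $|V_h|\to0$, we have $\mathbf 1_{D\setminus V_h}\nabla u_h\rightharpoonup\nabla u$. Hence
$$\liminf\int_{D\setminus V_h}|\nabla u_h|^p\ge\int_D|\nabla u|^p.$$

Spherical averaging does not increase the energy in $B_Q$, and $u_h$ vanishes on the hole. By the definition of capacity,
$$\int_{B_Q}|\nabla u_h|^p\ge\mu(Q)|m_Q(u_h)|^p.$$
The cubes exhaust $D$ in $\mu$-measure, so (6) shows that $\sum_Qm_Q(u_h)\mathbf 1_Q\to u$ in $L^p(\mu)$. Therefore
$$\liminf\int_{V_h}|\nabla u_h|^p\ge\int|u|^p\,d\mu.$$
Adding the two bounds gives $E(u)\le t$.

Consequently, $\{R_h\le t\}$ eventually lies in any given $L^p$-neighbourhood of $\{E\le t\}$. Lemma 1 gives $\{R_h\le t\}\preceq Z$, proving the claim.

Finally, fix a small $h$. By (S), all the maps $\Sigma X_l\to\{R_h<t_l\}$ can be chosen with supports in one compact subset of $\Omega_h$. Choose a connected $C^\infty$ domain $\Omega\Subset\Omega_h$ containing that subset. These maps remain available on $\Omega$. The maps in the other direction restrict to the smaller sublevel sets of $\Omega$. This proves Theorem C. ∎

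## 5. Proof of Theorem B

That the indices can differ on abstract spaces is classical [CF]. We need examples where the difference survives suspension. We use the following standard facts.

- An odd self-map of a sphere has odd degree (Borsuk).
- $\operatorname{coh}\Sigma X=\operatorname{coh}X+1$ [FR; PAO, Ch. 2].
- For a class $w\in H^1(\,\cdot\,;\mathbb F_2)$ on a connected complex, $w^2$ is its Bockstein. Thus $w^2=0$ exactly when $w:\pi_1\to\mathbb Z/2$ lifts to $\mathbb Z/4$.

For $r\ge1$, let $L_r$ be the quotient of $S^3\subset\mathbb C^2$ by the $2^r$-th roots of unity. Give it the involution induced by multiplication by $e^{\pi\mathbf i/2^r}$.

Identify $\mathbb C^2$ with the quaternions, with complex scalars acting on the right. Let $Y=S^3/\{\pm1,\pm\mathbf j\}$, the quotient by right multiplication, with involution induced by $x\mapsto x\mathbf i$.

All these spaces are lens spaces, so their first and second rational homology groups vanish. Lifting triangulations of their quotients makes them free complexes. Moreover,
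$$S^1\preceq L_{r+1}\preceq L_r\preceq\dots\preceq L_1\preceq Y\preceq S^2.\tag{7}$$
The first relation follows from path connectedness. The maps between the $L_r$ square both complex coordinates and normalize. The map $L_1\to Y$ is the quotient map. The last map is $x\mapsto x\mathbf j\bar x$.

**Lemma 5.** For $m\ge0$, the triple $(\operatorname{gen},\operatorname{coh},\operatorname{sph})$ equals
$$(m+3,\,m+2,\,m+2)\ \text{ on }\Sigma^mL_r,\qquad(m+3,\,m+3,\,m+2)\ \text{ on }\Sigma^mY.$$
Also, $\Sigma L_r\not\preceq\Sigma L_{r+1}$.

*Proof.* Let $X$ be $L_r$ or $Y$. By (7), $S^{m+1}\preceq\Sigma^mX\preceq S^{m+2}$. If either relation could be reversed, an odd self-map of $S^{m+1}$ or $S^{m+2}$ would factor through $\Sigma^mX$. Its degree would be zero, since the rational homology of $\Sigma^mX$ vanishes in those dimensions. This contradicts Borsuk's theorem, and determines $\operatorname{gen}$ and $\operatorname{sph}$.

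The fundamental group of $L_r/\pm$ is $\mathbb Z/2^{r+1}$. So $w$ lifts to $\mathbb Z/4$, and $\operatorname{coh}L_r=2$. The fundamental group of $Y/\pm$ is the quaternion group, whose abelianization is $(\mathbb Z/2)^2$. Its nonzero class $w$ does not lift, so $\operatorname{coh}Y=3$. The suspension formula gives the stated values.

For the last assertion, let $Z=\Sigma L_{r+1}$ and let $g:S^2\to Z$ be any odd map. The Gysin sequence with $\mathbb F_2$ coefficients contains
$$H^2(Z)\xrightarrow{\ \rm tr\ }H^2(Z/\pm)\xrightarrow{\ \cup w\ }H^3(Z/\pm).$$
Since $\operatorname{coh}Z=3$, we have $w^3=0$. Hence $w^2=\operatorname{tr}a$ for some $a$. By naturality, $\operatorname{tr}(g^*a)$ is the nonzero element of $H^2(\mathbb{RP}^2)$, so $g^*a\ne0$.

It follows that $g_*[S^2]\in H_2(Z;\mathbb Z)=\mathbb Z/2^{r+1}$ is not divisible by $2$, and so has order $2^{r+1}$. Thus $g$ cannot factor through $\Sigma L_r$, whose second homology is $\mathbb Z/2^r$. Since $S^2\preceq\Sigma L_r$, there is no odd map $\Sigma L_r\to Z$. ∎

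**Proof of B(1).** Apply Theorem C to the chain
$$S^1\preceq L_1\preceq Y\preceq S^2\preceq\Sigma L_1\preceq\Sigma Y\preceq S^3\preceq\cdots,$$
stopped at $S^{M-2}$. For each $4\le k\le M$, the following types occur at four consecutive levels.

| Type | gen | coh | sph |
|---|---|---|---|
| $S^{k-2}$ | $k-1$ | $k-1$ | $k-1$ |
| $\Sigma^{k-3}L_1$ | $k$ | $k-1$ | $k-1$ |
| $\Sigma^{k-3}Y$ | $k$ | $k$ | $k-1$ |
| $S^{k-1}$ | $k$ | $k$ | $k$ |

By Lemma 3(1), the values $\lambda_k^{\rm gen}$, $\lambda_k^{\rm coh}$ and $\lambda_k^{\rm sph}$ lie in the three successive open intervals between these levels. The value $\lambda_{k-1}^{\rm sph}$ lies below the first level. ∎

**Proof of B(2).** Let $X=\mathbb{RP}^{2M-1}$, with the involution induced by multiplication by $\mathbf i$ on $\mathbb C^M$. Its quotient has fundamental group $\mathbb Z/4$, so $\operatorname{coh}\Sigma X=3$. Stolz [St] proved that the genus of $X$, called its level there, is $M+1$, $M+2$ or $M+3$, depending on $M$ modulo $8$. In particular, $\operatorname{gen}\Sigma X\ge M$. Theorem C and Lemma 3(1) give $\lambda_M^{\rm gen}<t_1<\lambda_4^{\rm coh}$. ∎

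**Proof of B(3).** Apply Theorem C to $L_{M+1}\preceq\dots\preceq L_1$, obtaining levels $t_1<\dots<t_{M+1}$. By Lemmas 5 and 3(2), each of the $M$ intervals $(t_l,t_{l+1})$ contains an eigenvalue.

All the realized types have the same index triple $(4,3,3)$. By Lemma 3(1), the interval $[t_1,t_{M+1}]$ lies in $(\lambda_4^{\rm gen},\lambda_5^{\rm gen})$ and contains no term of any of the three sequences. ∎
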